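\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{subsection}

\newcommand\z{\mathbb{Z}}
\newcommand\oo{\mathbf{1}}
\newcommand\sh{\mathit{SH}}
\newcommand\mgl{\mathrm{MGL}}
\newcommand\kw{\mathrm{kw}}
\newcommand\ww{\mathbf{W}}
\newcommand\cp{\mathcal{P}}
\newcommand\tow{\mathcal{T}}
\newcommand\lan{\langle}
\newcommand\ra{\rangle}
\newcommand\ns{\{0\}}
\DeclareMathOperator\fil{Fil}
\DeclareMathOperator\homm{Hom}
\DeclareMathOperator\thom{Th}
\DeclareMathOperator\gr{Gr}
\DeclareMathOperator\scc{sc}
\DeclareMathOperator\holim{holim}
\DeclareMathOperator\spe{Spec}

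\begin{document}

\title{Comparing the slice and $\eta$-adic filtrations, and Voevodsky's convergence conjecture for the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the slice filtration on the homotopy groups of a finite motivic spectrum over a perfect field $k$ coincides with the $\eta$-adic one up to a bounded shift. The exponential characteristic of $k$ is inverted, and nothing is assumed about its cohomological dimension. We apply this to decide Voevodsky's convergence conjecture for the sphere spectrum: it holds if and only if $k$ is not formally real. More precisely, for $i>0$ the levels of the slice filtration on the $i$th Milnor--Witt stem of a field $F$ intersect in $W(F)[1/2]\otimes \pi_i^s$. We also compute the cokernel of the map from the stems to their slice completion, and prove the conjecture away from $2$ for all finite spectra over non-real fields. The main tool is a vanishing line modulo $\eta$ that comes from the Chow weight structure on $\mgl$-modules.
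\end{abstract}

\tableofcontents

\section*{Introduction}

A motivic spectrum $E$ has a slice tower $\dots\to f_{n+1}E\to f_nE\to\dots\to E$, and so its homotopy sheaves carry a decreasing filtration $\fil^n$. The slice spectral sequence cannot see elements that lie in all of its levels. Conjecture 13 of \cite{voe} predicts that there are no such elements if $E$ is a finite spectrum over a perfect field $k$. In this paper we compute the intersection $\bigcap_n\fil^n$ for the sphere spectrum $\oo$ over every perfect field, and find that the conjecture holds for $\oo$ exactly when $k$ is not formally real. The exponential characteristic $e$ of $k$ is inverted throughout; in characteristic zero the results are integral.

Let us recall what was known. Levine \cite{levgw} identified the slice filtration on the zeroth stem of the sphere with the filtration by powers of the fundamental ideal, which is separated. In \cite{levconv} he proved the conjecture (with $e$ inverted) for fields of finite cohomological dimension. He also recorded there Kriz's observation that it fails for odd Moore spectra over $\mathbb{R}$. Bachmann, Elmanto, and {\O}stv{\ae}r \cite{beo} proved convergence over fields of finite virtual cohomological dimension for spectra satisfying certain torsion conditions. R\"ondigs, Spitzweck, and {\O}stv{\ae}r \cite{rso} identified the slice completion of the sphere with its $\eta$-completion; this does not say what is lost in completing. As far as we know, the conjecture for the positive stems of the sphere was open for fields of infinite cohomological dimension. The usual passage to finitely generated subfields does not apply: an element of $\bigcap_n\fil^n$ is defined over such a subfield, but its infinitely many lifts need not be.

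Our results are as follows. First we compare two filtrations on an arbitrary finite spectrum $E$. Let $H_*$ be a homotopy group of $E$, graded by the powers of $\mathbb{G}_m$, and let $\eta$ be the Hopf map. We show (Theorem \ref{tcomp}) that there is a constant $c$ such that
$$\eta^{n+c}H_*\subset \fil^nH_*\subset\eta^{n-c}H_*\qquad\text{for all }n\ge c.$$
It follows that the slice completion of $E$ is its $\eta$-completion, and that away from $2$ the conjecture holds for all finite spectra over all non-real fields.

Next we treat the sphere, where the difficulty is at the prime $2$. For any extension $F/k$ and $i>0$ we prove (Theorem \ref{tsphere}) that
$$\textstyle\bigcap_n\fil^n\pi_i(\oo)_j(F)\cong W(F)[1/2]\otimes\pi_i^s;$$
here $W(F)$ is the Witt ring, $\pi_i^s$ is the classical stable stem, and $j$ is arbitrary. Thus the odd torsion coming from orderings, as in Kriz's example, is the only thing that the slice tower misses. We also show that the homotopy groups of the slice completion of $\oo$ are the ordinary completions of the groups $\pi_i(\oo)_j(k)$, and we express the cokernel of the completion map in terms of $W(k)$. Lastly, a finite cellular spectrum over an algebraically closed field remains convergent over all extensions of that field (Theorem \ref{tcell}).

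The method comes from Bondarko's paper \cite{bon}, where the slice filtration on Voevodsky's motives is compared with the dimension filtration. The comparison there is reduced to smooth projective varieties by means of the Chow weight structure: its non-negative half is generated by pure objects, and the slice functors respect this half. It is noted in Remark 2.1.2(3) of ibid.\ that the stable homotopy category has no Chow weight structure and contains non-zero infinitely effective compact objects. We show that for our purposes $\eta$ is the only obstacle. For $\mgl$-modules, where a weight structure exists, a lower bound on weights makes $f_n$ highly connective; this property descends from $\mgl$ to the cone of $\eta$. The remaining $\eta$-periodic part is handled by the resolution of Bachmann and Hopkins \cite{bh} together with two known facts about Pfister forms.

We make no claim about $2$-primary convergence for general finite spectra, nor about $p$-torsion in characteristic $p$.

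The paper is arranged as follows.

In \S\ref{sweights} we fix notation, recall what we need on slices and weights, and prove the vanishing line modulo $\eta$.

In \S\ref{scomp} we compare the slice filtration with the $\eta$-adic one and draw the first consequences.

In \S\ref{ssphere} we study the slice towers of $\eta$-periodic spectra and prove our results on the sphere and on cellular spectra.

\section{Weights and the connectivity of effective covers}\label{sweights}

The first two subsections consist mainly of known material.

In \S\ref{snot} we introduce notation and list some properties of the slice tower.

In \S\ref{spure} we define a class of spectra built from pure ones and relate it to weights for $\mgl$-modules.

In \S\ref{svan} we prove the vanishing theorem on which the rest of the paper depends.

\subsection{Notation and basics (on the slice tower)}\label{snot}

We fix a perfect field $k$ of exponential characteristic $e$.

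\begin{itemize}
\item $\sh$ is the full subcategory of the motivic stable homotopy category over $k$ formed by the spectra on which $e$ is invertible. All spectra are tacitly localized in this way; in particular, so is the unit $\oo$. Smooth varieties are of finite type over $k$, and $U_+$ denotes the suspension spectrum of such a variety $U$.

\item We write $E\{j\}=E\wedge\mathbb{G}_m^{\wedge j}$ and $E\lan j\ra=E\{j\}[j]$.

\item We put $H_{i,j}(U,E)=\homm(U_+[i],E\{j\})$ and denote by $\pi_i(E)_j$ the associated Nisnevich sheaf.\footnote{This is the sheaf $\Pi_{i,-j}(E)$ of \cite{levconv}, and $\pi_{i-j,-j}(E)$ in the usual bigrading.} For a field extension $F/k$ the group $\pi_i(E)_j(F)$ is the colimit of the sections over smooth $k$-subalgebras of $F$; it is a homological functor of $E$. Note that $\pi_i(E)_j(k)=H_{i,j}(\spe k,E)$.

\item The Hopf map $\eta:\oo\{1\}\to\oo$ gives natural maps $H_{i,j+1}(U,E)\to H_{i,j}(U,E)$, also denoted by $\eta$. The cone of $\eta:E\{1\}\to E$ is $E/\eta$; we call $E$ {\it $\eta$-periodic} if this cone is zero. $E[\eta^{-1}]$ is the homotopy colimit of $E\to E\{-1\}\to\cdots$.

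\item $\sh_{\ge m}$ is the class of those $E$ for which $\pi_i(E)_*=0$ for all $i<m$; we call them {\it $m$-connective}.

\item The {\it pre-aisle} generated by a class of objects is the smallest class containing it and closed under $[1]$, extensions, and coproducts (cf.\ \cite[\S1.1]{bon}). A pre-aisle is closed under cones and sequential homotopy colimits, hence under retracts.

\item A spectrum is {\it $n$-effective} if it lies in the localizing subcategory generated by all $U_+\{n\}$, and {\it effective} if this holds for $n=0$. The universal map from an $n$-effective spectrum to $E$ is $f_nE\to E$. The image of $H_{i,j}(U,f_nE)$ in $H_{i,j}(U,E)$ is $\fil^nH_{i,j}(U,E)$, and similarly for $\pi_i(E)_j(F)$. Recall that $f_nf_mE=f_nE$ for $n\ge m$.

\item A spectrum is {\it finite} if it belongs to the thick subcategory generated by the $X_+\{j\}$ with $X$ smooth projective and $j\in\z$.\footnote{Since $e$ is inverted, these are exactly the compact objects (see \cite[\S2.4]{bd}); we will not use this.}

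\item $E$ is {\it convergent} if $\bigcap_n\fil^n\pi_i(f_mE)_j(F)=\ns$ for all $i,j,m\in\z$ and all finitely generated $F/k$.
\end{itemize}

We take Voevodsky's conjecture in the form given in \cite[Conjecture 1]{levconv}: for finite $E$ the subsheaves $\fil^n$ of $\pi_i(f_mE)_j$ have zero intersection. A section of a homotopy sheaf over a connected smooth variety is determined by its value at the generic point. So a convergent spectrum satisfies the conjecture, whereas a non-zero intersection for $F=k$ refutes it.

\begin{lem}\label{lbasic}
Let $E\in\sh$.

1. The classes $\sh_{\ge m}$ come from a $t$-structure, and $U_+\{j\}\in \sh_{\ge 0}$. If $E\in\sh_{\ge m}$ then $H_{i,j}(U,E)=\ns$ for $i+\dim U<m$.

2. The functors $f_n$ are exact and respect coproducts, and $f_{n+1}(E\{1\})\cong (f_nE)\{1\}$.

3. $f_nE\in\sh_{\ge m}$ if and only if $\pi_i(E)_{-n}=0$ for all $i<m$. In particular, $f_n$ preserves $\sh_{\ge m}$.

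4. There is a natural splitting $E[1/2]=E^+\oplus E^-$ such that $\eta$ is zero on $E^+$ and invertible on $E^-$. The endomorphism ring of $\oo^-$ is $W(k)[1/2]$; thus $\oo^-=0$ if and only if $k$ is non-real.

5. The graded sheaves $\pi_i(E/\eta)_*$ are killed by $\eta^2$.
\end{lem}
\begin{proof}
Assertions 1 and 4 are due to Morel \cite{mor}; see also \cite[\S2]{hoy}. Assertion 2 is standard \cite{voe}.

By \cite[Proposition 4]{bslices}, an effective spectrum $Y$ with $\pi_i(Y)_0=0$ for $i<0$ lies in the pre-aisle generated by the $U_+$, and hence in $\sh_{\ge0}$. Since $\pi_i(f_nE)_{-n}=\pi_i(E)_{-n}$, assertion 3 follows by taking $Y=(f_nE)\{-n\}[-m]$.

Lastly, $\pi_i(E/\eta)_*$ is an extension of the kernel of $\eta$ on $\pi_{i-1}(E)_{*+1}$ by the cokernel of $\eta$ on $\pi_i(E)_*$. Both are killed by $\eta$.
\end{proof}

\subsection{Pure Thom spectra and weights for $\mgl$-modules}\label{spure}

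For a virtual vector bundle $\xi$ on a smooth variety $X$ we write $\thom(X,\xi)$ for its Thom spectrum; thus $\thom(X,\mathcal{O}^r)=X_+\lan r\ra$.

\begin{defi}
$\cp$ is the pre-aisle generated by the spectra $\thom(X,\xi)$, where $X$ is smooth projective and connected and $\xi$ has non-negative rank.\footnote{Without the restriction on the rank one obtains the non-negative half of the Chow $t$-structure of \cite{bkwx}.}
\end{defi}

We will use the following vanishing for algebraic cobordism (with $e$ inverted):
\begin{equation}\label{emgl}
\mgl^{a,b}(U)=\ns\quad\text{for }U\text{ smooth and }a>2b.
\end{equation}
It is a well-known consequence of the Hopkins--Morel--Hoyois description of the slices of $\mgl$; see \cite[\S8]{hoy}, and cf.\ \cite[Remark 3.4.3(1)]{bon}.

\begin{pr}\label{ppure}
1. The class $\cp$ is closed under smash products and contains $\oo/\eta$. Its elements are effective and $0$-connective.

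2. If $E$ is finite then $E\{t\}[s]\in\cp$ for some $s,t\in\z$.

3. If $E\in\cp$ then $\pi_i(\mgl\wedge E)_{-n}=0$ for $n>i$.

4. There is a distinguished triangle $\oo/\eta\to\mgl\to J\lan 2\ra$ with $J\in\cp$.
\end{pr}
\begin{proof}
1. The generators are closed under smash products, and $\oo/\eta$ is an extension of $\oo\lan1\ra$ by $\oo$. A virtual bundle is Zariski locally trivial, so the last claim follows from the Mayer--Vietoris triangles.

2. $E$ is obtained by extensions and retracts from finitely many objects $X_+\{j\}[l]$. Choose $t$ with $j+t\ge0$ and then $s$ with $l+s\ge j+t$ for all of them.

3. The property is preserved by $[1]$, extensions, and coproducts. So we may assume $E=\thom(X,\xi)$, with $X$ of dimension $d$ and $\xi$ of rank $r$. Atiyah duality and the Thom isomorphism give
$$H_{i,-n}(U,\mgl\wedge E)\cong \mgl^{2(d+r)-n-i,\ d+r-n}(U\times X).$$
This group vanishes for $n>i$ by \eqref{emgl}.

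4. We follow the proof of \cite[Theorem 3.8]{hoy}. Let $\gamma$ be the tautological bundle on the Grassmannian $\gr(m,r)$ of $m$-planes in $\mathbb{A}^r$, and put $M_{m,r}=\thom(\gr(m,r),\gamma-\mathcal{O}^m)$. Then $M_{1,2}\cong\oo/\eta$, and $\mgl$ is the homotopy colimit of the sequence
$$M_{1,2}\to M_{1,3}\to M_{2,4}\to M_{2,5}\to M_{3,6}\to\cdots.$$
The variety $\gr(m,r)$ contains two disjoint subvarieties: $\gr(m,r-1)$, of codimension $m$, and $\gr(m-1,r-1)$, of codimension $r-m$. The complement of each is an affine bundle over the other, with the latter as a section. Hence by homotopy purity the cones of $M_{m,2m}\to M_{m,2m+1}$ and of $M_{m,2m+1}\to M_{m+1,2m+2}$ are Thom spectra of rank $m+1\ge2$ over Grassmannians. These belong to $\cp\lan2\ra$, and so does the cone of $M_{1,2}\to\mgl$.
\end{proof}

\begin{rema}
Part 3 is a statement about weights. By \eqref{emgl} and duality, the modules $\mgl\wedge X_+\lan j\ra$, for $X$ smooth projective and $j\in\z$, form a negative class. So they generate a Chow weight structure, whose non-negative half is the pre-aisle that they generate \cite[Proposition 1.2.5]{bon}. The functor $\mgl\wedge-$ sends $\cp$ into this half, and part 3 expresses its orthogonality to the objects $\mgl\wedge U_+\lan n\ra[-1]$ of negative weight.

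By Lemma \ref{lbasic}(3), part 3 says that $f_n(\mgl\wedge E)$ is $n$-connective for every $E\in\cp$. This is the form in which we use the right weight-exactness of the slice functors \cite[Proposition 2.2.1(I)]{bon}.
\end{rema}

\subsection{A vanishing line modulo $\eta$}\label{svan}

Now we pass from $\mgl$ to $\oo/\eta$. It is essential for the induction that the bound below is the same for all elements of $\cp$.

\begin{theo}\label{tvan}
Let $E\in\cp$.

1. $\pi_i(E/\eta)_{-n}=0$ for $n>3i$.

2. $f_n(E/\eta)\in\sh_{\ge m+1}$ for $n>3m$.

3. For $n\ge 3i+3$ the map $f_nE\to f_n(E[\eta^{-1}])$ induces an isomorphism on $\pi_i(-)_*$.
\end{theo}
\begin{proof}
1. Put $A=\oo/\eta$. We use induction on $i$, for all $E\in\cp$ at once. For $i<0$ the sheaves vanish because $A\wedge E$ is $0$-connective. Since $J\lan2\ra\wedge E$ is $2$-connective, we have $\pi_0(A\wedge E)_*\cong\pi_0(\mgl\wedge E)_*$. So the case $i=0$ follows from Proposition \ref{ppure}(3).

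Let $i\ge1$ and $n\ge3i$. Smashing the triangle of Proposition \ref{ppure}(4) with $A\wedge E$ gives an exact sequence
$$\pi_{i-1}(A\wedge J\wedge E)_{-(n-2)}\to\pi_i(A\wedge A\wedge E)_{-n}\to\pi_i(\mgl\wedge A\wedge E)_{-n}.$$
The left term vanishes by the inductive assumption, since $J\wedge E\in\cp$ and $n-2>3(i-1)$. The right term vanishes since $A\wedge E\in\cp$ and $n>i$. So the middle term is zero. As $A\wedge A\wedge E$ is the cone of $\eta$ on $A\wedge E$, the map
$$\eta:\pi_i(A\wedge E)_{-n+1}\to\pi_i(A\wedge E)_{-n}$$
is an epimorphism for all $n\ge3i$. For $n>3i$ we apply this twice and find that $\pi_i(A\wedge E)_{-n}$ is the image of $\eta^2$. It is zero by Lemma \ref{lbasic}(5).

2. Combine assertion 1 with Lemma \ref{lbasic}(3).

3. The cone $C$ of $E\to E[\eta^{-1}]$ is a homotopy colimit of iterated extensions of the spectra $(E/\eta)\{-s\}$ with $s\ge1$. Hence $\pi_l(C)_{-n}=0$ for $n\ge3l$. So for $n\ge3i+3$ the spectrum $f_nC$ is $(i+2)$-connective.
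\end{proof}

\begin{rema}
The slope $3$ is not meant to be optimal. For $E=\oo$, vanishing ranges with a better slope and a comparison with the $\eta$-periodic stems were obtained in \cite{oro}, from the slices of the sphere and the Adams--Novikov $E_2$-term. The relation between $\mgl$-resolutions and $\eta$-completion is studied in \cite{man}. Our induction is of the kind used for vanishing lines in classical stable homotopy theory.
\end{rema}

\section{Comparing the slice filtration with the $\eta$-adic one}\label{scomp}

In \S\ref{sadic} we prove the comparison theorem.

In \S\ref{sappl} we apply it to Voevodsky's conjecture modulo $\eta$ and away from $2$, and to slice completions.

\subsection{The comparison theorem}\label{sadic}

\begin{theo}\label{tcomp}
Let $U$ be a smooth variety of dimension at most $d$, let $i,m\in\z$, and put $H_j=H_{i,j}(U,f_mE)$.

I. Assume $E\in\cp$ and $m\ge0$, and put $c=\max(m,3(i+d))$. Then for all $n\ge c$ and $j\in\z$ we have $\fil^{n+1}H_j=\eta\fil^nH_{j+1}$ and
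$$\eta^{n-m}H_{j+n-m}\subset\fil^nH_j\subset\eta^{n-c}H_{j+n-c}.$$

II. If $E$ is finite then there is a constant $c\ge0$, depending only on $E$, $m$, and $i+d$, such that for all $n\ge c$ and $j\in\z$ we have
$$\eta^{n+c}H_{j+n+c}\subset\fil^nH_j\subset\eta^{n-c}H_{j+n-c}.$$

III. Both assertions also hold, with $d=0$, for the groups $H_j=\pi_i(f_mE)_j(F)$, where $F$ is any extension of $k$.
\end{theo}
\begin{proof}
I. Applying $f_{n+1}$ to the triangle that defines $E/\eta$ gives a distinguished triangle
\begin{equation}\label{etilde}
(f_nE)\{1\}\stackrel{\tilde\eta}{\longrightarrow}f_{n+1}E\longrightarrow f_{n+1}(E/\eta).
\end{equation}
For $n\ge m$ the composition of $\tilde\eta$ with $f_{n+1}E\to f_mE$ equals the composition $(f_nE)\{1\}\to (f_mE)\{1\}\stackrel{\eta}{\to}f_mE$. Indeed, these two maps have an $m$-effective source and become equal after composing with $f_mE\to E$. Hence $\eta\fil^nH_{j+1}\subset\fil^{n+1}H_j$ for $n\ge m$. Since $\fil^mH_j=H_j$, we obtain the first inclusion.

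If $n\ge3(i+d)$ then the third term of \eqref{etilde} is $(i+d+1)$-connective by Theorem \ref{tvan}(2). So by Lemma \ref{lbasic}(1) the map
\begin{equation}\label{esurj}
\tilde\eta:H_{i,j+1}(U,f_nE)\to H_{i,j}(U,f_{n+1}E)
\end{equation}
is surjective; for the same reason it is bijective if $n\ge3(i+d)+3$. This proves the equality $\fil^{n+1}H_j=\eta\fil^nH_{j+1}$ for $n\ge c$. Iterating it gives the second inclusion.

II. Replacing $E$ by $E\{t\}[s]$ only shifts the indices. So by Proposition \ref{ppure}(2) we may assume $E\in\cp$. Then $f_mE=f_0E$ for $m\le0$, and assertion I applies.

III. The same proof works, since $\pi_i(Y)_j(F)=\ns$ for $Y\in\sh_{\ge i+1}$.
\end{proof}

\subsection{Applications to finite spectra}\label{sappl}

The {\it slice completion} of $E$ is $\scc(E)=\holim_n E/f_nE$. A spectrum is {\it $\eta$-complete} if it admits no non-zero maps from $\eta$-periodic ones. The {\it $\eta$-completion} of $E$ is the map from $E$ to an $\eta$-complete spectrum whose fibre is $\eta$-periodic.

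\begin{coro}\label{cfin}
Let $E$ be finite, and let $H_j$ be as in Theorem \ref{tcomp}.

1. For every $r>0$ the spectrum $E/\eta^r$ is convergent. In fact, the connectivity of $f_n(E/\eta^r)$ tends to infinity with $n$.

2. For large $n$ the group $(\fil^nH_j)[1/2]$ equals the summand $H_j^-$ of $H_j[1/2]$. Hence $E[1/2]$ is convergent for all finite $E$ if and only if $k$ is non-real.

3. The map $E\to\scc(E)$ is the $\eta$-completion of $E$.
\end{coro}
\begin{proof}
We may assume $E\in\cp$.

1. $E/\eta^r$ is an iterated extension of twists of $E/\eta$, so Theorem \ref{tvan}(2) applies.

2. By Lemma \ref{lbasic}(4), the image of any positive power of $\eta$ in $H_j[1/2]$ is $H_j^-$. So the first claim follows from Theorem \ref{tcomp}. If $k$ is non-real then $H_j^-=\ns$. If $k$ is real then $H_0^-=W(k)[1/2]\neq\ns$ for $E=\oo$, $U=\spe k$, and $i=m=0$.

3. For $n\ge0$ the spectrum $Q=E/f_nE$ is effective and admits no non-zero maps from $n$-effective spectra. So $\eta^n:Q\{n\}\to Q$ is zero, and $Q$ is $\eta$-complete. Hence $\scc(E)$ is $\eta$-complete too.

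The fibre of $E\to\scc(E)$ is $L=\holim f_nE$. The map $\eta:H_{i,j+1}(U,f_nE)\to H_{i,j}(U,f_nE)$ is the composition of \eqref{esurj} with the transition map of the tower, and \eqref{esurj} is bijective for large $n$. So $\eta$ induces isomorphisms on $\varprojlim_n$ and on $\varprojlim^1_n$. By the Milnor exact sequence it is bijective on $H_{*,*}(U,L)$ for all $U$; thus $L$ is $\eta$-periodic.
\end{proof}

\begin{rema}
1. For cellular spectra of finite type, part 3 is \cite[Theorem 3.50]{rso}.

2. If $e=2$ then $2$ is invertible in $\sh$ and $k$ is non-real. So in this case all finite spectra are convergent by part 2.
\end{rema}

\section{Convergence for the sphere spectrum}\label{ssphere}

In this section $e\ne2$.

In \S\ref{switt} we recall two properties of Witt rings.

In \S\ref{stow} we reduce the computation of $\bigcap_n\fil^n$ to $\eta$-periodic spectra, and describe the slice tower of connective Witt theory.

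In \S\ref{smain} we prove the main theorem.

In \S\ref{scell} we treat cellular spectra defined over quadratically closed fields.

\subsection{On powers of the fundamental ideal}\label{switt}

Let $F$ be a field of characteristic different from $2$, and let $I\subset W=W(F)$ be the fundamental ideal; we put $I^n=W$ for $n\le0$. The Hauptsatz of Arason and Pfister \cite{ap} says that a form of dimension less than $2^n$ whose class lies in $I^n$ is hyperbolic. In particular, $\bigcap_nI^n=\ns$. The next lemma is known (see \cite{ae}); we include the short argument.

\begin{lem}\label{lwitt}
Let $s\ge2$.

1. $\bigcap_n(2^sW+I^n)=2^sW$.

2. $2^sW\cap I^{n+s}=2^sI^n$ for all $n\ge0$.
\end{lem}
\begin{proof}
The element $2^s\in W$ is the class of the Pfister form $q=\lan1,1\ra^{\otimes s}$. If it is zero then there is nothing more to prove. So we may assume that $q$ is anisotropic; then $F$ has characteristic zero.

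1. Over the function field $F(q)$ of the quadric of $q$, an element of the intersection lies in all powers of the fundamental ideal, and so vanishes. The kernel of $W(F)\to W(F(q))$ is $qW$; see \cite[\S23]{ekm}.

2. Only the inclusion of the left side in the right one needs proof. Suppose that $qw\in I^{n+s}$ and $w\in I^r$ with $0\le r<n$. It suffices to move $w$ into $I^{r+1}$ without changing $qw$.

By \cite[Theorems 4.1 and 3.3]{ovv}, the ring $\bigoplus_l I^l/I^{l+1}$ is Milnor $K$-theory modulo $2$, and the annihilator of a non-zero pure symbol in it is generated by elements of degree one. The class of $w$ annihilates the class of $q$, which is non-zero by the Hauptsatz. Hence $w\equiv\sum_l p_lw_l$ modulo $I^{r+1}$, where the $p_l$ are one-fold Pfister forms with $qp_l\in I^{s+2}$. Since $qp_l$ has dimension $2^{s+1}$, it is zero in $W$. So we can replace $w$ by $w-\sum_lp_lw_l$.
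\end{proof}

\subsection{Slice towers of $\eta$-periodic spectra}\label{stow}

We fix an extension $F/k$ and an integer $j$. For $Y\in\sh$ and $n\ge0$ we put
$$T_i(Y)=\pi_i(Y)_j(F),\qquad T_i^n(Y)=\pi_i(f_nY)_j(F).$$
The groups $T_i^n(Y)$ form a tower $T_i^\bullet(Y)$ that maps to the constant tower $T_i(Y)$.

A tower of abelian groups is {\it pro-zero} if every term receives a zero transition map from some later term. Such towers form a Serre subcategory, and we denote the quotient abelian category by $\tow$. Two decreasing filtrations on a group give the same subobject of the constant tower in $\tow$ exactly when they define the same topology.

\begin{defi}
$Y$ is {\it regular} (for the given $F$ and $j$) if for every $i$ the morphism $T_i^\bullet(Y)\to T_i(Y)$ is a monomorphism in $\tow$, i.e., its kernel is pro-zero.
\end{defi}

Let $\ww$ be the $\eta$-periodic spectrum in the heart of the homotopy $t$-structure that equals the Witt sheaf in every degree. We need the following theorem of Bachmann \cite[Theorem 17]{bslices}.\footnote{It is stated there for the effective cover of Witt $K$-theory. The latter maps to $\ww$ isomorphically in non-positive degrees, so the two effective covers coincide.} The map $f_0\ww\to\ww$ identifies $\pi_0(f_0\ww)_l(F)$ with $I^l\subset W(F)$, and for $i\neq0$ there are isomorphisms of homotopy modules $\pi_i(f_0\ww)_*\cong\pi_i(H\z/2)_*$. In particular, $\eta$ acts by zero on the latter.

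\begin{pr}\label{ptow}
I. Let $E\in\cp$, and assume that $E[\eta^{-1}]$ is regular. Then $E$ is regular. Moreover, for all $i,m\in\z$ and all large $n$ the natural map gives an isomorphism
$$\fil^nT_i(f_mE)\cong\fil^nT_i(E[\eta^{-1}]).$$

II. Let $Y\in\sh_{\ge0}$, and assume that every homotopy module $\pi_i(Y)_*$ is either zero or isomorphic to $\ww_{(2)}$. Then $Y$ is regular, and the filtration $\fil^\bullet T_i(Y)$ defines the $I$-adic topology.
\end{pr}
\begin{proof}
I. We may assume $m\ge0$. For $n\ge3i+3$ we have $T_i^n(E)=T_i^n(E[\eta^{-1}])$ by Theorem \ref{tvan}(3). This gives the surjectivity of our map. It also shows that the kernels $K^n$ of $T_i^n(E)\to T_i(E[\eta^{-1}])$ form a pro-zero tower. They contain the kernels of $T_i^n(E)\to T_i(E)$, so $E$ is regular. For large $n$ the group $K^n$ maps to zero in $T_i^m(E)=T_i(f_mE)$, and this gives the injectivity.

II. The isomorphism $\eta^n:\ww\{n\}\to\ww$ identifies $(f_0\ww)\{n\}$ with $f_n\ww$. Under these identifications the transition maps of the slice tower become $\eta$. By Bachmann's theorem, $T_0^n(\ww)=I^{n+j}\subset W(F)$, while for $i\ne0$ all transition maps of $T_i^\bullet(\ww)$ are zero. The same holds after localizing at $2$, since $f_n$ respects coproducts.

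Now fix $i$ and consider the truncations of $Y$. The spectrum $\tau_{<i}Y$ is a finite extension of objects $\ww_{(2)}[l]$ with $l<i$. So the towers $T_i^\bullet(\tau_{<i}Y)$ and $T_{i+1}^\bullet(\tau_{<i}Y)$ are pro-zero, and $T_i^\bullet(\tau_{\ge i}Y)\to T_i^\bullet(Y)$ is an isomorphism in $\tow$. Next, $f_n\tau_{\ge i+1}Y$ is $(i+1)$-connective by Lemma \ref{lbasic}(3). Hence
$$T_i^n(\tau_{\ge i}Y)=T_0^n(\pi_i(Y)_*)=I^{n+j}T_i(Y).$$
All these identifications are compatible with the maps to $T_i(Y)$.
\end{proof}

\subsection{The main theorem}\label{smain}

Put $S=\oo[\eta^{-1}]$. We will use the following results of Bachmann and Hopkins \cite[Theorems 1.1 and 8.1]{bh}, which hold over every field of characteristic different from $2$. Connective Witt theory $\kw$ has homotopy modules $\pi_*(\kw)=\ww[\beta]$, with $\beta$ of degree $4$. There is a distinguished triangle
\begin{equation}\label{ebh}
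S_{(2)}\longrightarrow\kw_{(2)}\stackrel{\varphi}{\longrightarrow}\kw_{(2)}[4],
\end{equation}
where $\varphi(\beta^r)=(9^r-1)\beta^{r-1}$. Moreover, $T_i(S)=V_i(F)\oplus N_i(F)$, with the following notation.

\begin{itemize}
\item $N_i(F)=W(F)[1/2]\otimes\pi_i^s$ for $i>0$, and $N_i(F)=\ns$ for $i\le0$. This is a group of odd exponent.\footnote{This summand is computed by the real \'etale comparison theorem of \cite{bret}.}

\item $V_0(F)=W(F)$.

\item For $r>0$ let $2^s$ be the largest power of $2$ dividing $8r$; it is also the largest one dividing $9^r-1$. Then $V_{4r-1}(F)$ is the cokernel and $V_{4r}(F)$ is the kernel of multiplication by $2^s$ on $W(F)$.

\item $V_i(F)=\ns$ for all other $i$.
\end{itemize}

We give $V_i(F)$ the topology that it inherits from the $I$-adic topology of $W(F)$, as a quotient or as a subgroup. It is separated by the Hauptsatz and Lemma \ref{lwitt}(1). We write $\widehat V_i(F)$ for the completion.

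\begin{theo}\label{tsphere}
Let $i,j,m\in\z$.

I. Let $F$ be any extension of $k$. For large $n$ the group $\fil^n\pi_i(f_m\oo)_j(F)$ maps isomorphically onto a subgroup $V^n\oplus N_i(F)$ of $\pi_i(S)_j(F)$, and the $V^n$ form a basis of neighbourhoods of zero in $V_i(F)$. Consequently,
$$\textstyle\bigcap_n\fil^n\pi_i(f_m\oo)_j(F)\cong N_i(F).$$

II. Voevodsky's convergence conjecture holds for $\oo$ if and only if $k$ is non-real.

III. The group $\pi_i(\scc\oo)_j(k)$ is the completion of $\pi_i(\oo)_j(k)$ for the slice (equivalently, the $\eta$-adic) filtration, and there is an exact sequence
$$0\to N_i(k)\to\pi_i(\oo)_j(k)\to\pi_i(\scc\oo)_j(k)\to\widehat V_i(k)/V_i(k)\to0.$$
\end{theo}
\begin{proof}
I. We start by localizing at $2$; in this paragraph $W$ and $I^n$ stand for their $2$-localizations. The triangle \eqref{ebh} gives a long exact sequence of the towers $T_*^\bullet$ that maps to the long exact sequence of the constant towers $T_*$. By Proposition \ref{ptow}(II), the tower $T_i^\bullet(\kw_{(2)})$ is the subobject $I^\bullet T_i(\kw_{(2)})$ of the constant one. In particular, it is zero in $\tow$ unless $i$ is a non-negative multiple of $4$. The map induced by $\varphi$ between these subobjects is the restriction of the map between the constant towers. In degree $4r>0$ it is thus multiplication by $2^s$ times a unit. Therefore the morphism $T_i^\bullet(S_{(2)})\to T_i(S_{(2)})$ is isomorphic in $\tow$ to
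$$\begin{array}{ll}
I^\bullet\to W&\text{if }i=0,\\[2pt]
I^\bullet/2^sI^\bullet\to W/2^sW&\text{if }i=4r-1>0,\\[2pt]
I^\bullet\cap V_i(F)\to V_i(F)&\text{if }i=4r>0,
\end{array}$$
and to $0\to0$ for all other $i$. The first and the third of these are inclusions. The kernel of the second is the tower $(2^sW\cap I^n)/2^sI^n$, and by Lemma \ref{lwitt}(2) the composition of any $s$ consecutive transition maps in it is zero. So $S_{(2)}$ is regular, and the filtration on $T_i(S_{(2)})=V_i(F)_{(2)}$ defines the topology inherited from $W$.

Next we invert $2$. The spectrum $S[1/2]=\oo^-$ is effective, being a summand of $\oo[1/2]$. As it is $\eta$-periodic, it is $n$-effective for every $n$. So the map $T_i^n(S)\to T_i(S)$ becomes bijective after inverting $2$. Its kernel and cokernel are thus $2$-primary torsion groups, and do not change under localization at $2$. We conclude that $S$ is regular, and that $\fil^nT_i(S)$ is the preimage of $\fil^nT_i(S_{(2)})$.

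This preimage has the form $V^n\oplus N_i(F)$. The $V^n$ define the required topology: for $i\neq0$ the group $V_i(F)$ is already $2$-local, and for $i=0$ we use that $W(F)/I^n$ is killed by $2^n$. It remains to apply Proposition \ref{ptow}(I) to $E=\oo$ and to recall that $V_i(F)$ is separated.

II. If $k$ is non-real then $W(F)[1/2]=0$ for every $F/k$, so $\oo$ is convergent by assertion I. If $k$ is real then a signature maps $N_3(k)$ onto $\z[1/2]\otimes\pi_3^s=\z/3$, so the conjecture fails.

III. We take $F=k$ and put $G=T_i(\oo)$. There are exact sequences
$$0\to G/\fil^nG\to T_i(\oo/f_n\oo)\to\ker\bigl(T_{i-1}^n(\oo)\to T_{i-1}(\oo)\bigr)\to0.$$
The right terms form a pro-zero tower, since $\oo$ is regular by Proposition \ref{ptow}(I). The transition maps between the left terms are surjective. Hence $\varprojlim^1_n T_i(\oo/f_n\oo)=\ns$ for all $i$, and the Milnor exact sequence gives $T_i(\scc\oo)=\varprojlim_n G/\fil^nG$. By Theorem \ref{tcomp} this is also the $\eta$-adic completion.

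The map from $G$ to this limit has kernel $\bigcap_n\fil^nG$ and cokernel $\varprojlim^1_n\fil^nG$. By assertion I these groups are $N_i(k)$ and $\varprojlim^1_n V^n=\widehat V_i(k)/V_i(k)$, respectively.
\end{proof}

\begin{rema}
1. Over every non-real field the stems embed into their $\eta$-completions, and in the degrees $i\equiv1,2\pmod 4$ this embedding is an isomorphism. Over a real field the same is true up to the odd torsion subgroup $N_i(k)$.

2. The theorem cannot be obtained by showing that $\oo$ is slice complete, as happens for fields of finite cohomological dimension. Indeed, if $I^n(k)\ne\ns$ for all $n$ then $\widehat V_0(k)\ne V_0(k)$. To see this, choose non-zero $2r$-fold Pfister forms $q_r$ for $r\ge1$, and suppose that $\sum_rq_r$ converges to $w\in W(k)$. For large $R$ the element $w-\sum_{r\le R}q_r$ of $I^{2R+2}$ is represented by a form of dimension less than $4^{R+1}$, and so vanishes. Comparing $R$ with $R+1$ gives $q_{R+1}=0$, a contradiction.

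3. The inversion of $e$ enters our arguments through \eqref{emgl}. For recent work on $\mgl$ and the sphere at the characteristic see \cite{bhchar}.
\end{rema}

\subsection{Cellular spectra defined over quadratically closed fields}\label{scell}

A spectrum is {\it finite cellular} if it lies in the thick subcategory generated by the $\oo\{j\}$, $j\in\z$. In the next theorem the extension $F$ is arbitrary; it may have infinite cohomological dimension.

\begin{theo}\label{tcell}
Assume that $k$ is quadratically closed and that $E$ is finite cellular. Then $\bigcap_n\fil^n\pi_i(f_mE)_j(F)=\ns$ for all $i,j,m\in\z$ and every extension $F/k$.
\end{theo}
\begin{proof}
The endomorphism ring of $S$ is $W(k)=\z/2$. So for any $\eta$-periodic $Y$ the group $Y_i=\homm(S[i],Y)$ is a vector space over $\z/2$. Applying the functors $T_i^n$ and $T_i$ to the elements of $Y_i$ gives compatible natural maps
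\begin{equation}\label{euct}
Y_i\otimes T_0^\bullet(S)\to T_i^\bullet(Y),\qquad Y_i\otimes T_0(S)\to T_i(Y).
\end{equation}
The tensor products are taken over a field, so these are transformations of homological functors of $Y$ with values in $\tow$.

We check that they are isomorphisms for $Y=S$. We have $S=S_{(2)}$, and $\varphi$ is zero on homotopy modules because $2=0$ in $W(k)$. So \eqref{ebh} shows that $T_i(S)$ is either zero or a free $W(F)$-module generated by the non-zero element of $S_i$. Thus the second map is bijective. By the proof of Theorem \ref{tsphere}(I), the towers $T_0^\bullet(S)$ and $T_i^\bullet(S)$ are the subobjects of $T_0(S)$ and $T_i(S)$ given by the $I$-adic filtrations. Hence the first map is an isomorphism in $\tow$.

It follows that the maps \eqref{euct} are isomorphisms for all $Y$ in the thick subcategory generated by $S$. This subcategory contains $Y=E[\eta^{-1}]$, since $S\{j\}\cong S$. So $T_i^\bullet(Y)\to T_i(Y)$ is isomorphic in $\tow$ to the inclusion $Y_i\otimes I^\bullet\subset Y_i\otimes W(F)$. Thus $Y$ is regular, and $\bigcap_n\fil^nT_i(Y)=\ns$ by the Hauptsatz. After a twist and a shift we may assume $E\in\cp$, and Proposition \ref{ptow}(I) finishes the proof.
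\end{proof}

\end{document}
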